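# A Fatou–Shishikura inequality for repelling cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a rational map of degree $d$ has at most $CdM^5$ cycles with period in $[n,2n)$ and multiplier of modulus at most $M$, where $C$ is an absolute constant. The bound requires no condition on the combinatorics, and it covers the near-parabolic cycles. We deduce that the geometric pressure of every rational map can be computed from its periodic orbits, and that periodic points equidistribute at rate $nd^{-n}$. The main tools are a thick-thin decomposition, the Tube Lemma, and the Flux Lemma.

## 1. Introduction

Fatou proved that a rational map of degree $d\ge2$ has only finitely many non-repelling cycles. Shishikura obtained the sharp bound $2d-2$ [Sh], Epstein refined it [E], and Eremenko and Lyubich extended it to entire functions of finite type [EL]. These results stop at the unit circle, and finiteness fails beyond it. The Feigenbaum polynomial has a cycle of period $2^j$ for every $j$, and the multipliers of these cycles are bounded [Su].

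Such weakly repelling cycles accompany renormalization. Every quadratic-like level with *a priori* bounds carries one, and near-parabolic dynamics is organized by multipliers close to $1$. Control of these regimes is the central difficulty in the MLC conjecture, and it has been obtained one combinatorial class at a time. Dudko and Lyubich treated bounded combinatorics [DL]. Kahn, Kapiamba and Lyubich reached primitive types that approach the cusp along parabolic tails [KKL]. Bounds uniform over all combinatorics are conjectured in [D].

In this article we control the *number* of weakly repelling cycles, uniformly over all maps and all combinatorics. Our results do not establish MLC at any new parameter.

### 1.1. Statement of the main result

A map has *finite type* if it is rational of degree at least two, or transcendental meromorphic in $\mathbb C$ with finitely many singular values. We write $s(f)$ for the number of singular values in $\hat{\mathbb C}$, so $s(f)\le 2d-2$ in degree $d$.

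**Theorem A.** *There is an absolute constant $C$ with the following property. Let $f$ be a rational map or an entire function of finite type, and let $n\ge1$ and $M\ge1$. Then $f$ has at most $C\,s(f)M^5$ cycles with period in $[n,2n)$ and multiplier of modulus at most $M$.*

In particular, a rational map of degree $d$ has $O(dM^5\log 2n)$ such cycles of period at most $n$. The Feigenbaum polynomial shows that the logarithm is sharp. Thus weakly repelling cycles of an arbitrary map are as sparse as the levels of $O(dM^5)$ renormalization towers.

For fixed points we get a better exponent, and the degree plays no role.

**Theorem B.** *Every map $f$ of finite type has at most $C\,s(f)M^3$ fixed points with multiplier of modulus at most $M$, where $M\ge1$ and $C$ is absolute.*

The linear dependence on $s(f)$ is sharp. Flexible Lattès maps show that the exponent of $M$ cannot be below $2$.

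The closest earlier results known to us are the refinement of the Fatou–Shishikura count for parabolic cycles by Buff and Epstein [BE], and the theorem of Martens, de Melo and van Strien that real cycles of large period of a non-flat $C^2$ interval map are uniformly repelling [MMS].

We give two applications. The *geometric pressure* of a rational map is
$$P(t)=\sup_\nu\Big(h_\nu(f)-t\int\log|f'|\,d\nu\Big),$$
where $\nu$ ranges over invariant probability measures on the Julia set $J$. Przytycki, Rivera-Letelier and Smirnov showed that the standard definitions of $P(t)$ agree, but for the definition by periodic orbits they needed an additional hypothesis [PRS]. That definition is known to agree for topological Collet–Eckmann maps [PRS] and for certain classes of polynomials [BMS], [P]. To our knowledge the general case was open.

**Theorem C.** *For every rational map of degree at least two and every $t\geq0$,*
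$$\limsup_{n\to\infty}\frac1n\log\sum_{z\in J,\ f^n(z)=z}|(f^n)'(z)|^{-t}=P(t).$$

Lyubich proved that periodic points equidistribute to the measure of maximal entropy $\mu_f$ [L]. Rates of order $(nd^{-n})^{1/2}$ for Lipschitz observables are due to Favre and Rivera-Letelier over number fields [FR] and to Gauthier and Vigny in general [GV]; see also [DK] for polynomials. For smooth observables we obtain the square of this rate.

**Theorem D.** *For every rational map $f$ of degree $d\ge2$ there is a constant $C_f$ such that, counting with multiplicity,*
$$\Big|\,d^{-n}\sum_{f^n(z)=z}\varphi(z)-\int\varphi\,d\mu_f\Big|\le C_f\,n\,d^{-n}\,\|\varphi\|_{C^2}$$
*for all $n\ge1$ and $\varphi\in C^2(\hat{\mathbb C})$.*

### 1.2. Outline of the proof

We mark the first $O(n)$ iterates of the singular values. The complement has hyperbolic area $O(sn)$, and each cycle being counted has at least $n$ points. So it suffices to bound the number of periodic points by the area.

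A periodic point whose multiplier stays away from $1$ is isolated at the scale of the marked set. In the thick part this gives the bound directly. In the thin part the return map is close to a power map, and we use the Grötzsch inequality.

Near-parabolic points can cluster at arbitrarily small scales, so they need another argument. Those of period $k$ are zeros of $X_k=f^k-\mathrm{id}$. We count them by the flux of $\log|X_k|$ through the outer layer of the region where $f^k$ is near the identity. Layers for different periods could overlap. To prevent this we divide $X_k$ by the closest return of period less than $n$, which makes the layers disjoint. Since iterates commute, the gradient of the normalized function is still bounded by the hyperbolic density.

Three ingredients are borrowed. The use of Gauss–Bonnet to get a bound linear in the number of marked objects follows the uniform thick-thin decomposition of [KL] and [KKL, Appendix A]; our version for punctures rests on the Beardon–Pommerenke estimate [BP]. The Grötzsch argument is the one behind Thurston obstructions [DH]. The commutator estimate is in the spirit of the Zassenhaus lemma, as used by Ghys [G].

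Section 2 contains preliminaries. Section 3 reduces Theorems A and B to three cases, which are treated in Sections 4, 5 and 6. Sections 7 and 8 prove Theorems C and D. The thick-thin decomposition and the Flux Lemma are proved in the appendices.

### 1.3. Future perspective

We have not optimized the exponents of $M$. A more substantial problem is to pass from counting the return maps with bounded multiplier to their precompactness, as asked in [D].

### 1.4. Terminology and notation

We write $D(z,r)$ for a Euclidean disk and $\lambda_U$ for the hyperbolic density of $U$, with curvature $-1$. *Period* means exact period, and $\rho$ denotes the multiplier. Constants in $O(\cdot)$ and $\asymp$ are absolute, except in Sections 7 and 8, where they may depend on $f$.

We use Koebe's theorems as follows. If $h$ is univalent on $D(w,r)$, then its image contains $D(h(w),|h'(w)|r/4)$, and $h'(w')/h'(w)=1+O(|w'-w|/r)$ for $|w'-w|\le r/2$. Also, if $U\subset\mathbb C$ is a domain and $a\in\mathbb C$ lies in the component of $\hat{\mathbb C}\setminus U$ containing $\infty$, then
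$$\lambda_U(z)\ge \frac1{2|z-a|}.\tag{1.1}$$

## 2. Marked sets and tubes

In Sections 2–6 we fix a map $f$ of finite type with $s=s(f)$, and an integer $n\ge1$. If $f$ is transcendental and has poles, we require $n=1$.

### 2.1. Marked sets

Consider the points $f^j(a)$, where $a$ is a singular value or one of $0,1,\infty$, ignoring undefined iterates. Let $A$ be the set of finite such points with $0\le j<2n$. Let $B$ be the corresponding set with $0\le j<4n$. Then $|B|=O(sn)$. We put
$$\delta(z)=\operatorname{dist}(z,A).$$

An iterate $g=f^k$ is *admissible* if $1\le k<2n$. In this case $g^{-1}(\mathbb C\setminus A)$ lies in $\mathbb C$ and covers $\mathbb C\setminus A$ under $g$. So $g$ has univalent inverse branches on each disk $D(w,\delta(w))$. Moreover
$$g(A)\subset B\cup\{\infty\}.\tag{2.1}$$

### 2.2. Tubes

A *cluster* is a set $K\subset B$ that meets $A$ and satisfies $\operatorname{dist}(K,B\setminus K)>\operatorname{diam}K$. For each cluster choose a *center* $a\in K\cap A$. Its *tube* is
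$$T=\{r<|z-a|<R\},\qquad r=\operatorname{diam}K,\quad R=\operatorname{dist}(a,B\setminus K).$$
We allow $r=0$ or $R=\infty$. Every tube is disjoint from $B$.

The *depth* of $z$ in $T$ is the smaller of $\log(|z-a|/r)$ and $\log(R/|z-a|)$. For $z\notin A$, let $y(z)$ be the maximum of $1$ and the depths of $z$ in all tubes. This function changes by at most $1$ on $D(z,\delta(z)/2)$. We define the *weight*
$$\tau(z)=\frac1{y(z)\,\delta(z)}.$$

**Lemma 2.1** (Thick-thin decomposition).

1. *There are $O(sn)$ tubes.*
2. *Suppose $z$ has depth $y\ge2$ in a tube with center $a$. Then every point $a'\in A$ nearest to $z$ satisfies $|a'-a|\le e^{-y}|z-a|$. In particular $|z-a|/2\le\delta(z)\le|z-a|$.*
3. *We have $\int_{\mathbb C}\tau^2=O(sn)$, and $\int_{\{y\le Y\}}\delta^{-2}=O(snY)$ for all $Y\ge1$.*

The proof is in Appendix A.

### 2.3. Isolated fixed points

**Lemma 2.2.** *There is an absolute $\kappa\in(0,1/10)$ with the following property. Let $h$ be a univalent inverse branch of a map $g$ on $D(z,r)$ with $h(z)=z$. Suppose $\rho=g'(z)$ satisfies $|\rho-1|\ge1/200$. Then $z$ is the only fixed point of $h$ in $D(z,\kappa r)$, and the only fixed point of $g$ in the disk of radius $\kappa r/(4\max(1,|\rho|))$ about $z$.*

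*Proof.* For small $\kappa$, Koebe's theorem gives $|h'-1/\rho|\le\frac12|1/\rho-1|$ on $D(z,\kappa r)$. So $h-\mathrm{id}$ is injective there. The second disk lies in $h(D(z,\kappa r))$, and a fixed point of $g$ in this set is a fixed point of $h$. ∎

### 2.4. The Tube Lemma

For a tube $T$ as above, put $\Sigma=\{\log r<\operatorname{Re}\zeta<\log R\}$ and $p(\zeta)=a+e^\zeta$. The depth of $\zeta\in\Sigma$ is its distance to $\partial\Sigma$, which equals the depth of $p(\zeta)$.

**Lemma 2.3** (Tube Lemma). *There is an absolute $C_1$ with the following property. Let $g$ be admissible, and let $z\in T$ have depth $y$. Put*
$$\sigma=\frac{(z-a)g'(z)}{g(z)-a}.$$
*Suppose $|g(z)-z|\le|z-a|/10$ and $y\ge C_1\max(1,|\sigma|)$. Let $T'$ be the component of $g^{-1}(T)$ containing $z$. Then there is an integer $m\ne0$ with $|m|\le5|\sigma|$ such that:*

1. *$T'$ is an annulus separating $a$ from $\infty$, and it covers $T$ with degree $|m|$.*
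2. *There is a univalent $H:\Sigma\to\mathbb C$ such that $p\circ H$ maps $\Sigma$ onto $T'$, $\ g\circ p\circ H=p$, and $H(\zeta+2\pi im)=H(\zeta)+2\pi i$.*
3. *At points of depth $y'\ge C_1|m|/10$, the quantity $|mH'-1|$ is at most $1/4$ and is $O(|m|/y')$. In particular $|\sigma-m|=O(m^2/y)$.*

*Proof.* The point $g(z)$ has depth at least $y-1$. So for large $C_1$,
$$\lambda_{T'}(z)=|g'(z)|\,\lambda_T(g(z))\le\frac{2|\sigma|}{(y-1)|z-a|}<\frac1{2|z-a|}.$$
By (2.1), $a\notin T'$. By (1.1), $T'$ separates $a$ from $\infty$. A connected covering space of an annulus is simply connected or is an annulus of finite degree, so (1) holds.

Lift $p$ to a universal covering $h:\Sigma\to T'$ with $g\circ h=p$, and put $H=\log(h-a)$. The core curve of $T'$ winds once around $a$. This gives the functional equation, for a suitable sign of $m$. If $H(\zeta)=H(\zeta')$, then $\zeta'-\zeta\in2\pi im\mathbb Z$, and the functional equation forces $\zeta'=\zeta$. This proves (2).

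Choose $\zeta_1$ with $h(\zeta_1)=z$. Then $H'(\zeta_1)=1/\sigma$. The disk $D(\zeta_1,26|\sigma|)$ lies in $\Sigma$, and by Koebe's theorem its image contains $H(\zeta_1)+2\pi i$. Injectivity gives $2\pi|m|<26|\sigma|$.

Finally, $1/m$ is the average of $H'$ on the segment from $\zeta$ to $\zeta+2\pi im$. By Koebe's theorem this average equals $H'(\zeta)(1+O(|m|/y'))$, which proves (3). ∎

## 3. Trichotomy

Fix $M\ge1$. Let $Z$ be the set of periodic points in $\mathbb C\setminus A$ with period in $[n,2n)$ and $|\rho|\le M$.

Choose an absolute $C_2\ge\max(C_1,400)$ so large that the following holds: whenever Lemma 2.3 is applied to a fixed point of depth at least $C_2$ and gives $m=1$, then $|\sigma-1|\le1/100$. We call $z\in Z$

- *near-parabolic* if $|\rho-1|\le1/100$;
- *shallow* if $|\rho-1|>1/100$ and $y(z)<2C_2M$;
- *deep* if $|\rho-1|>1/100$ and $y(z)\ge2C_2M$.

**Proposition 3.1.** *The number of near-parabolic points is $O(sn)$.*

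**Proposition 3.2.** *The number of shallow points is $O(snM^5)$. If $n=1$, it is $O(sM^3)$.*

**Proposition 3.3.** *The number of deep points is $O(snM^5)$. If $n=1$, it is $O(sM^2)$.*

*Proof of Theorems A and B.* The set $A\cup\{\infty\}$ has $O(sn)$ points. By the three propositions, the cycles in Theorem A therefore contain $O(snM^5)$ points in total. Each has at least $n$ points, which proves Theorem A. Taking $n=1$ gives Theorem B. ∎

## 4. The near-parabolic case

For $1\le k<2n$ put $X_k(z)=f^k(z)-z$.

### 4.1. Near-identity regions

**Lemma 4.1.** *Let $z\notin A$ satisfy $|X_k(z)|\le\delta(z)/10$ and $|X_k'(z)|\le1/2$. Then $X_k$ is holomorphic on $D(z,\delta(z)/20)$, and $|X_k''|=O(\tau(z))$ there. Moreover, for any point $a'\in A$ nearest to $z$,*
$$|(z-a')X_k'(z)-X_k(z)|=O\big(\delta(z)/y(z)\big).\tag{4.1}$$

*Proof.* Write $g=f^k$, $\delta=\delta(z)$ and $y=y(z)$. The inverse branch on $D(g(z),\delta/2)$ sending $g(z)$ to $z$ has derivative of modulus at least $2/3$ at the center. Hence $g$ maps $D=D(z,\delta/12)$ into $D(g(z),\delta/2)$. If $y$ is bounded, the lemma follows from Cauchy's estimates.

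Suppose $y$ is large, and let $z$ have depth $y$ in a tube with center $a$. In Lemma 2.3 we have $|\sigma-1|\le2/3$, so $m=1$. Points of $g(D)$ have depth at least $y-1$. Part (3) of that lemma therefore gives
$$\frac{(w-a)g'(w)}{g(w)-a}=1+O(1/y)\qquad\text{on }D.$$
Thus the function
$$\Psi(w)=(w-a)X_k'(w)-X_k(w)=(w-a)g'(w)-(g(w)-a)$$
is $O(\delta/y)$ on $D$. Since $\Psi'(w)=(w-a)X_k''(w)$, Cauchy's estimate bounds $X_k''$. By Lemma 2.1(2), replacing $a$ by $a'$ changes $\Psi(z)$ by $O(e^{-y}\delta)$. This gives (4.1). ∎

Let $\epsilon>0$ be a small absolute constant. For $\beta\in\{1/100,\,1/4\}$, let $\Omega_k(\beta)$ be the union of those components of
$$\{z\in\mathbb C\setminus A:\ |X_k(z)|<\epsilon\,\delta(z)\}$$
that contain a point where $|X_k'|\le\beta$.

**Lemma 4.2.** *If $\epsilon$ is small enough, then $|X_k'|<2\beta$ on $\Omega_k(\beta)$.*

*Proof.* Otherwise one of these components contains a point $z$ with $|X_k'(z)|=2\beta$. By Lemma 4.1, there is an absolute $\eta\in(0,1/20)$ such that $|X_k'-X_k'(z)|\le\beta/2$ on $D=D(z,\eta\delta(z))$. If $\epsilon<\eta/200$, then on $\partial D$ we have
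$$|X_k|\ge\big(\tfrac32\beta\eta-\epsilon\big)\delta(z)>2\epsilon\,\delta(z)\ge\epsilon\delta .$$
So the component lies in $D$. But $|X_k'|>\beta$ on $D$, a contradiction. ∎

### 4.2. The closest return

For $z\in\mathbb C\setminus A$, let $\ell(z)$ be the minimum of $\epsilon\delta(z)$ and the numbers
$$|X_r(z)|\qquad\text{with }1\le r<n\text{ and }z\in\Omega_r(1/4).$$
Let $E=A\cup\{\infty\}\cup\{\ell=0\}$. This is a compact countable set.

On $\partial\Omega_r(1/4)\setminus A$ we have $|X_r|=\epsilon\delta$, so $\ell$ is locally Lipschitz. The function $-\log\delta=\max_{a\in A}(-\log|z-a|)$ is subharmonic off $A$, and $-\log|X_r|$ is harmonic on $\Omega_r(1/4)$ away from the zeros of $X_r$. By the gluing lemma for subharmonic functions, $-\log\ell$ is subharmonic off $E$.

For $n\le k<2n$, define on $V_k=\Omega_k(1/100)\setminus E$ the subharmonic function
$$u_k=\log\frac{100\,|X_k|}{\ell}.$$
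Put $U_k=\{u_k<0\}$ and $\Lambda_k=\{-1<u_k<0\}$. Since $|X_k|<\epsilon\delta/100$ on $U_k$, the closure of $U_k$ in $\mathbb C\setminus E$ lies in $V_k$.

The next two lemmas are the core of the argument.

**Lemma 4.3.** *The sets $U_k$, for $n\le k<2n$, are pairwise disjoint.*

**Lemma 4.4.** *We have $|\nabla u_k|=O(\tau)$ almost everywhere on $\Lambda_k$.*

*Proof of Proposition 3.1.* Let $z$ be near-parabolic of period $k$. Then $z\in\Omega_k(1/100)$. Also $\ell(z)>0$, because $X_r(z)\ne0$ for $r<n$. So $u_k$ has a logarithmic pole at $z$, of Riesz mass at least $2\pi$.

By the Flux Lemma (Lemma B.1), the number of these points is at most $\frac1{2\pi}\int_{\Lambda_k}|\nabla u_k|^2$. Lemmas 4.3, 4.4 and 2.1 give
$$\sum_{n\le k<2n}\int_{\Lambda_k}|\nabla u_k|^2=O\Big(\int_{\mathbb C}\tau^2\Big)=O(sn).\tag{4.2}$$
This proves the proposition. ∎

*Proof of Lemma 4.3.* Suppose $z\in U_k\cap U_{k'}$ with $k<k'$. Put $r=k'-k$, so $1\le r<n$. For small $\epsilon$, Lemmas 4.1 and 4.2 give $|X_k'|,|X_{k'}'|\le1/20$ on $D(z,\epsilon\delta(z))$.

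By the contraction principle there is a point $z'$ with $f^k(z')=z$ and $|z'-z|\le2|X_k(z)|$. Then $f^r(z)=f^{k'}(z')$, so
$$|X_r(z)|=|X_{k'}(z')-X_k(z')|\le|X_{k'}(z)|+\tfrac65|X_k(z)|<\ell(z).$$
Moreover $(f^r)'(z)=(f^{k'})'(z')/(f^k)'(z')$ lies within $1/4$ of $1$. Hence $z\in\Omega_r(1/4)$, and so $\ell(z)\le|X_r(z)|$. This is a contradiction. ∎

*Proof of Lemma 4.4.* On $\Lambda_k$ we have $|X_k|\asymp\ell$. At almost every point $z$, the function $\ell$ and its gradient agree with those of one of the following:

- $\epsilon|z-a'|$, where $a'\in A$ is nearest to $z$;
- $|X_r|$, where $r<n$ and $z\in\Omega_r(1/4)$.

In the first case $|X_k|\asymp\delta$, and (4.1) gives
$$|\nabla u_k|=\Big|\frac{X_k'}{X_k}-\frac1{z-a'}\Big|=O(\tau).$$

In the second case $|X_k|\asymp|X_r|$. The relation $f^k\circ f^r=f^r\circ f^k$ reads
$$X_k\big(z+X_r(z)\big)-X_k(z)=X_r\big(z+X_k(z)\big)-X_r(z).$$
Lemma 4.1 applies to both $X_k$ and $X_r$. Taylor's formula therefore gives, at $z$,
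$$X_k'X_r-X_r'X_k=O\big(\tau\,(|X_k|^2+|X_r|^2)\big).$$
Dividing by $X_kX_r$, we obtain $|\nabla u_k|=|X_k'/X_k-X_r'/X_r|=O(\tau)$. ∎

## 5. The shallow case

*Proof of Proposition 3.2.* Put $c=\kappa/40$. We claim that two shallow points $z,z'$ with $|z-z'|<c\,\delta(z)/M^2$ coincide.

Let $k,k'$ be their periods. Koebe's theorem, applied to the inverse branch fixing $z'$, shows that $f^{k'}$ maps $D(z',\delta(z')/4M)$ into $D(z',\delta(z'))$. By the Schwarz lemma, $|f^{k'}(z)-z'|\le4M|z-z'|$. Hence
$$|f^{k'}(z)-z|<\kappa\,\delta(z)/4M .$$
The point $f^{k'}(z)$ is fixed by $f^k$, so it equals $z$ by Lemma 2.2. Thus $k$ divides $k'$. Both lie in $[n,2n)$, so $k=k'$. A second application of Lemma 2.2 gives $z'=z$.

It follows that the disks $D(z,c\,\delta(z)/2M^2)$ about shallow points are disjoint. They lie in $\{y\le2C_2M+1\}$, and the integral of $\delta^{-2}$ over each is $\asymp M^{-4}$. By Lemma 2.1(3), there are $O(snM^5)$ of them.

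If $n=1$, Lemma 2.2 shows directly that the disks $D(z,\kappa\delta(z)/8M)$ are disjoint. The same count then gives $O(sM^3)$. ∎

## 6. The deep case

By Lemma 2.1(1), it suffices to count the deep points in a single tube $T$. Let $a$ be its center. Put $t(w)=\log|w-a|$, so that $T=\{t_-<t<t_+\}$, and let $L=t_+-t_-\le\infty$.

We first treat one iterate at a time.

**Lemma 6.1.** *An admissible iterate $g$ has $O(M^2)$ fixed points of depth at least $C_2M$ in $T$ with $|g'|\le M$ and $|g'-1|>1/100$.*

*Proof.* Apply Lemma 2.3 at such a point $z$, where $\sigma=g'(z)$. We obtain $T'$, $H$ and $m$, with $|m|\le5M$. By the choice of $C_2$, we have $m\ne1$.

Let $\Sigma_0\subset\Sigma$ be the convex set of points of depth at least $C_2M$. On $\Sigma_0$ we have $|mH'-1|\le1/4$. Hence
$$\operatorname{Re}H\text{ varies by less than }8\text{ on each vertical line in }\Sigma_0.\tag{6.1}$$

*The number of annuli.* By (6.1), each annulus $T'$ that arises contains an essential Jordan curve of $T$. These annuli are disjoint and separate $a$ from $\infty$, so they are nested. In any finite collection of them, all but the innermost and the outermost lie between two such curves, and hence in $T$. Each has modulus at least $\operatorname{mod}(T)/5M$.

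If $\operatorname{mod}T<\infty$, the Grötzsch inequality shows that there are at most $5M+2$ annuli. If $\operatorname{mod}T=\infty$, there are at most two, since the region between two disjoint Jordan curves has finite modulus.

*The number of points in one annulus.* Each point in question is $p(H(\zeta))$ for some $\zeta\in\Sigma_0$ with $H(\zeta)-\zeta\in2\pi i\mathbb Z$. Since $|H'-1/m|\le1/4$ and $|1/m-1|\ge1/2$, the map $H-\mathrm{id}$ is injective on $\Sigma_0$. Replacing $\zeta$ by $\zeta+2\pi im$ gives the same point and changes $H(\zeta)-\zeta$ by $2\pi i(1-m)$. So $T'$ contains at most $|m-1|$ of the points. ∎

This proves Proposition 3.3 for $n=1$. To compare different periods we need one more observation.

**Lemma 6.2.** *Let $z\in Z$ have period $k$ and depth at least $2C_2M$ in $T$. There is a closed interval $I(z)$, with endpoint $t(z)$ and length at least $L/80M$, such that whenever $t(w)\in I(z)$, the point $f^k(w)$ has depth at least $C_2M$ in $T$.*

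*Proof.* Take $H$ and $m$ from Lemma 2.3 for $g=f^k$. Put $t_1=t_-+C_2M$ and $t_2=t_+-C_2M$. On the strip $t_1\le\operatorname{Re}\zeta\le t_2$ we have $m\operatorname{Re}H'\ge3/4$, and (6.1) holds.

Consider the Jordan curves $p\circ H(\{\operatorname{Re}\zeta=t_i\})$ for $i=1,2$. They lie on opposite sides of the circle $\{t=t(z)\}$. Their distances from it, measured by $t$, are at least
$$\frac{|t_i-t(z)|}{10M}-8>0 .$$
The map $f^k$ sends the region between the curves into $\{t_1\le t\le t_2\}$.

Since $L\ge4C_2M$, one of the numbers $|t_i-t(z)|$ is at least $L/4$. The corresponding distance is at least $L/80M$, which gives $I(z)$. If some $t_i$ is infinite, we apply the argument to finite values tending to it, and $I(z)$ is a half-line. ∎

*Proof of Proposition 3.3.* Let $Z_T$ be the set of deep points that have depth at least $2C_2M$ in $T$. It is finite by Lemma 6.1. We must show $|Z_T|=O(M^5)$.

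Fix $z\in Z_T$, of period $k$. Suppose $t(z)\in I(z')$ for some $z'\in Z_T$ of period $k'$. Then $f^{k'}(z)$ is a point of the cycle of $z$ with depth at least $C_2M$ in $T$. By Lemma 6.1 there are $O(M^2)$ such points. Each determines $k'$ modulo $k$, and hence determines $k'$, because $k\ge n$. For each $k'$, Lemma 6.1 leaves $O(M^2)$ choices of $z'$. So $t(z)$ lies in $O(M^4)$ of the intervals $I(z')$.

Divide $(t_-,t_+)$ into $80M+O(1)$ segments of length at most $L/80M$, using a single segment if $L=\infty$. In one segment, consider the points $z'$ whose interval extends to the right of $t(z')$. The rightmost value $t(z')$ lies in all of these intervals, so there are $O(M^4)$ such points. The same holds for intervals extending to the left. Summing over the segments gives $|Z_T|=O(M^5)$. ∎

## 7. Pressure

Let $f$ be rational of degree $d\ge2$. An *$\varepsilon$-bunch of order $n$* is a set $Q$ of fixed points of $f^n$ such that $f^i(Q)$ has spherical diameter at most $\varepsilon$ for every $i\geq0$. We use the following result, whose assumption is called Hypothesis H in [PRS].

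**Theorem 7.1** (Przytycki, Rivera-Letelier, Smirnov). *Suppose that for every $\theta>0$ there is $\varepsilon>0$ such that, for all $n$, every $\varepsilon$-bunch of order $n$ has at most $e^{\theta n}$ points. Then the formula of Theorem C holds for all $t\geq0$.*

Theorem C therefore follows from the next proposition.

**Proposition 7.2.** *Every rational map of degree $d\ge2$ satisfies Hypothesis H.*

*Proof.* It suffices to treat large $n$, since for boundedly many $n$ we may shrink $\varepsilon$ until all bunches are single points.

Let $Q$ be a bunch of order $n$, and put $g=f^n$. After rotating the sphere, $Q\subset D(0,1)$. Fix a finite forward invariant set $F$ with at least three points. In this proof, let $A$ consist of $0$ and the finite points among $F$, $g(\infty)$ and the critical values of $g$. Then $|A|=O(n)$. As before, put $\delta=\operatorname{dist}(\cdot,A)$.

*Discarding $O(n)$ points.* By Theorem B, $g$ has $O(n)$ fixed points with $|g'|\le2$. Let $L_0$ be a spherical Lipschitz constant for $f$. By Cauchy's estimate, $|g''|=O(L_0^{2n})$ on disks of radius $\asymp L_0^{-n}$ about points of $Q$. So the points of $Q$ with $|g'|>2$ are $2cL_0^{-2n}$-separated, for some $c>0$. At most $|A|$ of them have $\delta<cL_0^{-2n}$.

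Let $Q'$ be the set of points of $Q$ with $|g'|>2$ and $\delta\ge cL_0^{-2n}$. We may assume that $Q'$ contains a point $z_0$.

*Coding by preimages.* Let $\eta<\kappa/2$. Taking nets in dyadic disks about the points of $A$, we find a set $N$ of $O(\eta^{-2}n^2)$ points such that every $z\in Q'$ has some $w(z)\in N$ with $|w(z)-z|\le\eta\delta(z)$. Let $h_z$ be the inverse branch of $g$ on $D(z,\delta(z))$ that fixes $z$.

The map $z\mapsto h_z(w(z))$ is injective on $Q'$. Indeed, suppose $z$ and $z'$ have the same image, with $\delta(z)\ge\delta(z')$. Then $w(z)=w(z')$, and the two branches agree on their common domain. So $z'\in D(z,\kappa\delta(z))$ is fixed by $h_z$, and $z'=z$ by Lemma 2.2.

The maps $f^i\circ h_z$, for $0\le i\le n$, omit $F$. By Montel's theorem, if $\eta$ is small in terms of $\varepsilon$, the orbit of $h_z(w(z))$ stays within $2\varepsilon$ of the orbit of $z_0$ up to time $n$.

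*Counting preimages.* Fix an integer $q$. Critical points in $J$ are not periodic. So there is $r>0$ such that the orbit of $z_0\in J$ comes within $r$ of any given critical point at most once in $q$ consecutive steps. Choose $\varepsilon$ so that $f$ is injective on every $2\varepsilon$-ball whose center is at least $r$ from the critical points.

Pulling back one step at a time, we see that each $w\in N$ has at most $d^{(2d-2)(1+n/q)}$ preimages under $g$ that follow $z_0$ within $2\varepsilon$. Therefore
$$|Q|=O\big(\eta^{-2}n^2\,d^{(2d-2)(1+n/q)}\big).$$
Choosing $q$ large, and then $r$, $\varepsilon$ and $\eta$, gives $|Q|\le e^{\theta n}$ for all large $n$. ∎

## 8. Equidistribution

Let $\omega$ be the spherical probability measure, and let
$$[x,z]=\frac{|x-z|}{\sqrt{1+|x|^2}\sqrt{1+|z|^2}}.$$

**Proposition 8.1.** *For a rational map $f$ of degree $d\ge2$, we have $\int\big|\log[f^n(z),z]\big|\,d\omega(z)=O(n)$.*

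*Proof of Theorem D.* Put $g=f^n$, and let $\Pi$ be the counting measure of its fixed points, with multiplicity. Then
$$\tfrac1{2\pi}\Delta\log[g(z),z]=\Pi-g^*\omega-\omega .$$
There is a continuous function $\phi$ with $\omega=\mu_f+\frac1{2\pi}\Delta\phi$, and $g^*\mu_f=d^n\mu_f$. Hence
$$\Pi-d^n\mu_f=\omega+\tfrac1{2\pi}\Delta\big(\log[g(z),z]+\phi\circ g\big).$$
Pairing with $\varphi$ and applying Proposition 8.1 gives the theorem. ∎

*Proof of Proposition 8.1.* The Julia set contains a horseshoe, that is, an expanding invariant Cantor set $K$ of positive dimension. It carries a probability measure $\nu$ with bounded logarithmic potential. Choose coordinates with $K\subset\mathbb C$. We may assume $n$ is so large that $|g'|>2$ on $K$, where $g=f^n$.

Apply Sections 2 and 4 to the map $g$, with the period window $[1,2)$. Then $|A|=O(n)$ and $\ell=\epsilon\delta$. Write $X$, $u$, $U$ for $X_1$, $u_1$, $U_1$. We have
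$$\big|\log[g(z),z]\big|\le\log(2+2|z|^2)+\log^+\frac1\delta+\log^+\frac{\delta}{|X|}.$$
The first two terms have integral $O(|A|)=O(n)$. We estimate the third on $U$ and off $U$.

*On $U$.* Let $W$ be the function associated to $u$ by the Flux Lemma. On $U$ the third term is at most $|W|+O(1)$. By (4.2), the total variation of $\Delta W$ is $O(n)$. Also $W=0$ on $K$, because $|g'-1|<1/50$ on $U$.

Write $\omega-\nu=\frac1{2\pi}\Delta G$ with $G$ bounded. Since $W\le0$,
$$\int|W|\,d\omega=-\int W\,d(\omega-\nu)=-\frac1{2\pi}\int G\,d(\Delta W)=O(n).$$

*Off $U$.* It suffices to show that $\{|X|\le e^{-t}\delta\}\setminus U$ has $\omega$-measure $O(e^{-2t})$ for large $t$. Let $z\notin A$ lie in this set. Then $|g'(z)-1|>1/100$, since otherwise $z\in U$.

Let $h$ be the inverse branch of $g$ sending $w=g(z)$ to $z$. It is univalent on $D(w,\delta(z)/2)$, and
$$|h'(w)-1|\ge\tfrac1{101}\max(1,|h'(w)|),\qquad |h(w)-w|\le e^{-t}\delta(z).$$
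By Koebe's theorem, $h$ has a fixed point $z_0$ with $|z_0-w|=O\big(e^{-t}\delta(z)/\max(1,|h'(w)|)\big)$. Its multiplier under $g$ is $\rho=g'(z)(1+O(e^{-t}))$, so $|\rho-1|\ge1/200$. It follows that
$$|z-z_0|=O\big(e^{-t}r(z_0)\big),\qquad\text{where } r(z_0)=\frac{\kappa\,\delta(z_0)}{8\max(1,|\rho|)}.$$
By Lemma 2.2, the disks $D(z_0,r(z_0))$ are pairwise disjoint. Since $0\in A$, the density of $\omega$ varies by a bounded factor on each of them. The set in question therefore has measure $O(e^{-2t})$. ∎

## Appendix A. Thick-thin decomposition

*Proof of Lemma 2.1.* (1) Suppose two clusters $K,K'$ intersect and neither contains the other. Then
$$\operatorname{diam}K\ge\operatorname{dist}(K',B\setminus K')>\operatorname{diam}K',$$
and the reverse inequality holds by symmetry. This is impossible. So any two clusters are nested or disjoint, and there are fewer than $2|B|$ of them.

(2) Points of $A$ outside the cluster are at distance at least $(e^y-1)|z-a|>|z-a|$ from $z$. So $a'$ lies in the cluster, whose diameter is at most $e^{-y}|z-a|$.

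(3) Let $z\notin B$ have $y(z)\le2$, and let $a\in A$ be nearest to $z$. We claim that some $b\in B$ satisfies
$$e^{-4}\le|b-a|/\delta(z)\le e^4 .$$
Otherwise $\{b\in B:|b-a|<e^{-4}\delta(z)\}$ is a cluster, and $z$ has depth at least $3$ in its tube.

The density $\lambda_{\mathbb C\setminus\{0,1\}}$ is bounded below on bounded sets. Hence
$$\lambda_{\mathbb C\setminus B}(z)\ge\lambda_{\mathbb C\setminus\{a,b\}}(z)\ge c/\delta(z)$$
for an absolute $c>0$. By Gauss–Bonnet, the hyperbolic area of $\mathbb C\setminus B$ is $2\pi(|B|-1)$. Thus $\int_{\{y\le2\}}\delta^{-2}=O(sn)$.

Every other point $z$ has depth $y(z)>2$ in some tube, and $\delta(z)\ge|z-a|/2$ there. In one tube, the points of depth at most $Y$ have area at most $4\pi Y$ in the metric $|dz|/|z-a|$. Likewise, the integral of $(\text{depth})^{-2}$ over the points of depth at least $2$ is at most $2\pi$. Summing over the $O(sn)$ tubes proves both estimates. ∎

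## Appendix B. The Flux Lemma

Define $\Phi(t)=-t^2/2$ for $-1\le t\le0$, and $\Phi(t)=t+1/2$ for $t\le-1$.

**Lemma B.1** (Flux Lemma). *Let $E\subset\hat{\mathbb C}$ be compact and countable, with $\infty\in E$. Let $u$ be subharmonic on an open set $V\subset\mathbb C\setminus E$, with $e^u$ locally Lipschitz. Suppose that the closure of $U=\{u<0\}$ in $\mathbb C\setminus E$ lies in $V$, and that*
$$I=\int_{\{-1<u<0\}}|\nabla u|^2<\infty .$$
*Put $W=\Phi(u)$ on $U$ and $W=0$ elsewhere. Then $\Delta W$ is a signed measure on $\hat{\mathbb C}$ of total variation at most $2I$. Moreover, the Riesz measure $\Delta u$ gives mass at most $I$ to the set $\{u\le-1\}$.*

*Proof.* Put $\psi=\min(1,-u)$ on $U$ and $\psi=0$ elsewhere. This function is locally Lipschitz off $E$, and its support there lies in $V$. Let $\xi$ be the measure $|\nabla u|^2\,dx\,dy$ on $\{-1<u<0\}$, which has mass $I$.

Off $E$ we have $\nabla W=\psi\nabla u$. The product rule gives
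$$\Delta W=\psi\,\Delta u+\nabla\psi\cdot\nabla u=\psi\,\Delta u-\xi .$$

Near a point of $E$, work in a local coordinate and add to $W$ a logarithmic potential with Laplacian $\xi$. The sum is subharmonic off $E$. It is bounded above, because $W\le0$. Since $E$ is polar, the sum extends subharmonically across $E$.

Therefore $\Delta W+\xi$ is a positive measure on $\hat{\mathbb C}$ that dominates $\psi\,\Delta u$. Its total mass is $I$, because $\Delta W$ has total mass zero. Both assertions follow. ∎

## References

[BE] X. Buff and A. Epstein, *A parabolic Pommerenke–Levin–Yoccoz inequality*, Fund. Math. 172 (2002).

[BMS] I. Binder, N. Makarov and S. Smirnov, *Harmonic measure and polynomial Julia sets*, Duke Math. J. 117 (2003).

[BP] A. Beardon and Ch. Pommerenke, *The Poincaré metric of plane domains*, J. London Math. Soc. 18 (1978).

[D] D. Dudko, *On the MLC Conjecture and the Renormalization Theory in Complex Dynamics*, arXiv:2512.24171.

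[DH] A. Douady and J. H. Hubbard, *A proof of Thurston's topological characterization of rational functions*, Acta Math. 171 (1993).

[DK] T.-C. Dinh and L. Kaufmann, *Equidistribution speed of periodic points for complex polynomials*, preprint.

[DL] D. Dudko and M. Lyubich, *MLC at Feigenbaum points*, arXiv:2309.02107.

[E] A. Epstein, *Infinitesimal Thurston rigidity and the Fatou–Shishikura inequality*, arXiv:math/9902158.

[EL] A. Eremenko and M. Lyubich, *Dynamical properties of some classes of entire functions*, Ann. Inst. Fourier 42 (1992).

[FR] C. Favre and J. Rivera-Letelier, *Équidistribution quantitative des points de petite hauteur sur la droite projective*, Math. Ann. 335 (2006).

[G] É. Ghys, *Sur les groupes engendrés par des difféomorphismes proches de l'identité*, Bol. Soc. Brasil. Mat. 24 (1993).

[GV] T. Gauthier and G. Vigny, *Quantitative equidistribution of periodic points for rational maps*, preprint.

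[KKL] J. Kahn, A. Kapiamba and M. Lyubich, *MLC for parabolically bounded primitive renormalization*, arXiv:2606.27272.

[KL] J. Kahn and M. Lyubich, *A priori bounds for some infinitely renormalizable quadratic: IV. Elephant Eyes*, arXiv:2601.21905.

[L] M. Lyubich, *Entropy properties of rational endomorphisms of the Riemann sphere*, Ergodic Theory Dynam. Systems 3 (1983).

[MMS] M. Martens, W. de Melo and S. van Strien, *Julia–Fatou–Sullivan theory for real one-dimensional dynamics*, Acta Math. 168 (1992).

[P] F. Przytycki, *Geometric pressure and periodic orbits for iteration of quadratic polynomials*, preprint.

[PRS] F. Przytycki, J. Rivera-Letelier and S. Smirnov, *Equality of pressures for rational functions*, Ergodic Theory Dynam. Systems 24 (2004).

[Sh] M. Shishikura, *On the quasiconformal surgery of rational functions*, Ann. Sci. École Norm. Sup. 20 (1987).

[Su] D. Sullivan, *Bounds, quadratic differentials, and renormalization conjectures*, AMS Centennial Publications II (1992).
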